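\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\vol}{vol}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\hh}{\hat h}
\newcommand{\ov}{\overline}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{con}[thm]{Conjecture}
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{D}[thm]{Definition}

\title[Torsion anomalous points and greatest common divisors]{The torsion anomalous conjecture\\ for greatest common divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

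\begin{abstract}
Let $Z$ be a closed subscheme of dimension $d$ of an abelian variety. By the torsion anomalous conjecture, the algebraic subgroups of codimension greater than $d$ meet $Z$ only inside finitely many proper subgroups. We prove that, with exceptions of the same kind, the points of the subgroups of codimension at least $d+2$ are not even close to $Z$: their generalized greatest common divisor with $Z$ is at most $\epsilon\hh+O(1)$. The points may have any degree, and the bound $d+2$ is optimal. We deduce a form of Silverman's gcd inequality which is uniform along subvarieties, and a bound for torsion anomalous intersections modulo primes.
\end{abstract}

\maketitle

\section{Introduction}

Varieties are irreducible throughout, and varieties and points are defined over $\Qb$ unless we say otherwise. Let $A$ be an abelian variety and $\hh$ the N\'eron--Tate height of an ample symmetric line bundle on it. A subvariety of $A$ is \emph{weak-transverse} if no proper algebraic subgroup contains it. We write $A^{[r]}$ for the union of the algebraic subgroups of codimension at least $r$, and we put
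\[A^{[r]}_\eta=\{x+y : x\in A^{[r]},\ \hh(y)\le\eta\}.\]

The Torsion Anomalous Conjecture of Bombieri, Masser and Zannier \cite{BMZ}, which is the abelian case of the conjectures of Zilber and Pink, can be put as follows.

\begin{con}[Torsion Anomalous Conjecture]\label{TAC}
If $Z\subset A$ has dimension $d$, then $Z\cap A^{[d+1]}$ lies in a finite union of proper algebraic subgroups.
\end{con}

For $Z$ of codimension $2$ in a power of an elliptic curve, this is due to Checcoli, Veneziano and Viada \cite{CVV} in the CM case and to Hubschmid and Viada \cite{HV} in general. In an arbitrary abelian variety, curves were treated by Habegger and Pila \cite{HP}; for codimension $2$ see \cite{HP,BD}. A proof of the whole conjecture appears in the recent preprint \cite{OAI}.

The conjecture concerns points which lie on $Z$. One can also ask about points which are congruent to $Z$ modulo a large ideal. This is measured by the following function of Silverman \cite{Si1,Si2}.

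\begin{D}
Let $Z$ be a closed subscheme of a projective variety, cut out by forms $f_1,\dots,f_r$ of degree $q$. The \emph{generalized greatest common divisor} of a point $x$ with $Z$ is
\[h_Z(x)=\sum_v\log\frac{\max_i|x_i|_v^q}{\max_j|f_j(x)|_v},\]
where the places carry their usual weights. We put $h_Z(x)=+\infty$ for $x\in Z$.
\end{D}

Up to a bounded function, $h_Z$ depends only on $Z$, it commutes with pull-back, and for a Cartier divisor it is the usual height. If $Z$ is the origin of $E^N$ and $x\in E^N(\QQ)$, the finite places contribute the logarithm of the gcd of the denominators $D_{x_1},\dots,D_{x_N}$. Outside $Z$ one always has $h_Z\ll\hh+1$. For points over a fixed number field, Vojta's conjecture predicts much more, see \cite{Si2}.

\begin{con}[Vojta, Silverman]\label{GCD}
Let $K$ be a number field of definition of $A$, let $\codim Z\ge2$ and $\epsilon>0$. Then $h_Z\le\epsilon\hh+O(1)$ on $A(K)$, outside a proper closed subset of $A$.
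\end{con}

The toric analogue was proved with the Subspace Theorem by Bugeaud, Corvaja and Zannier \cite{BCZ,CZ} and by Levin \cite{Le}. The case of abelian surfaces is the subject of the recent preprint \cite{Sur}. These results concern finitely generated groups.

Our main theorem contains both conjectures. It gives the inequality of Conjecture \ref{GCD} on the sets of Conjecture \ref{TAC}, whose points have unbounded degree and in general lie in no group of finite rank.

\begin{thm}\label{main}
Let $Z$ be a closed subscheme of dimension $d$ of an abelian variety $A$, and let $\epsilon>0$. There are constants $C,\eta>0$ and a finite union $\mathcal E$ of proper algebraic subgroups of $A$ such that
\begin{enumerate}
\item[(i)] $Z\cap A^{[d+1]}_\eta\subset\mathcal E$;
\item[(ii)] $h_Z(x)\le\epsilon\hh(x)+C$ for every $x\in A^{[d+2]}_\eta\setminus\mathcal E$.
\end{enumerate}
\end{thm}

The point of the theorem is (ii). Part (i), which is Conjecture \ref{TAC} with the neighbourhoods studied by Viada \cite{Vi}, comes out of the same proof; we do not use \cite{OAI} or \cite{Sur}. No non-degeneracy is assumed on $Z$. The number $d+2$ cannot be lowered: if $\gamma\in E$ is not torsion and $Z=\{(0,\gamma)\}\subset E^2$, then $h_Z$ is comparable with $\hh$ at the points $(n\gamma,\gamma)$.

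We give three consequences. The first includes Conjecture \ref{GCD}.

\begin{cor}\label{cor1}
For a subgroup $\Gamma\subset A$ of finite rank, $h_Z\le\epsilon\hh+O(1)$ on $\Gamma+A^{[d+2]}$, outside finitely many translates of proper abelian subvarieties.
\end{cor}

Silverman's original question concerns the multiples of one point $y$. The second corollary lets $y$ run over all algebraic points of a variety, with a single constant.

\begin{cor}\label{cor2}
Let $V$ be a subvariety of an abelian variety $A'$, let $Z\subset A$ have codimension at least $\dim V+2$, and let $\epsilon>0$. There are a constant $C$ and finitely many non-zero homomorphisms $(\alpha_j,\beta_j)$ on $A\times A'$ such that
\[h_Z(\phi y)\le\epsilon\big(\hh(\phi y)+\hh(y)\big)+C\]
for all $y\in V$ and $\phi\in\Hom(A',A)$ with $(\alpha_j\phi+\beta_j)y\neq0$ for every $j$.

In particular, if $A$ is simple and $V\subset A$ has codimension at least $2$, then $h_{\{0\}}(ny)\le\epsilon n^2\hh(y)+C$ for all non-torsion $y\in V$ and all $n\ge C$.
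\end{cor}

The third concerns intersections over the ring of integers, where the arithmetic B\'ezout theorem gives a bound of order $\|\phi\|^{2d+2}$. It is the abelian analogue, for isolated points, of the Unlikely Intersection Bound conjectured for tori by Campagna and Dill \cite{CD}.

\begin{cor}\label{cor3}
Let $\mathcal A,\mathcal B$ be abelian schemes over a ring of $S$-integers of a number field $K$, with generic fibres $A,B$. Let $V\subset A$ be weak-transverse, defined over $K$ and of dimension $d\le\dim B-2$, and let $\mathcal V$ be its closure in $\mathcal A$. For every $\epsilon>0$ there are a constant $C$ and finitely many proper algebraic subgroups of $A$ such that, for each surjective $\phi\in\Hom(A,B)$ whose kernel lies in none of them,
\[\sum_\xi e_\xi\log\#k(\xi)\le\epsilon\|\phi\|^{2d+2}+C.\]
Here $\xi$ runs over the isolated closed points of the scheme $\mathcal V\cap\ker\phi$, and $e_\xi$ is the Hilbert--Samuel multiplicity of its ideal in $\mathcal O_{\mathcal V,\xi}$.
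\end{cor}

Unlike the height bound of \cite{HV}, our results are not effective, and we prove no uniformity in $A$ or $Z$.

The proof splits a sequence of counterexamples into pieces whose heights grow at different rates. The pieces of large height are treated by the method of Vojta and Faltings \cite{Vo,Fa}, together with an intersection count which detects codimension $2$. The use of a Vojta inequality on factors of different sizes is not new, compare \cite{Di,BDK,OAI}, and the combination of real homomorphisms with Ax's theorem goes back to R\'emond \cite{Re} and Habegger \cite{Ha}. The main difficulty is that a piece of large height may be a huge multiple of a piece of bounded height and growing degree. We deal with it by working on the Zariski closure of the Galois orbits. There we use the argument of Ullmo and Zhang \cite{Ul,Zh2}, which was applied to real homomorphisms in \cite{DM}, and Ikoma's arithmetic Diskant inequality \cite{Ik}.

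\section{Preliminaries}

We fix an embedding $\Qb\subset\CC$. Every abelian variety $G$ carries a fixed ample symmetric line bundle $M_G$, with N\'eron--Tate height $\hh$. This height is a positive definite form on $G(\Qb)\otimes\RR$.

\subsection{Real homomorphisms}
A \emph{real homomorphism} is an element $\psi$ of $\Hom(G,G')\otimes\RR$. It acts on $G(\Qb)\otimes\RR$, with $\hh(\psi x)\ll\|\psi\|^2\hh(x)$, and it acts faithfully and $\CC$-linearly on Lie algebras. For an abelian subvariety $B\subset G$ we write $\psi(B)$ for $\psi(\Lie B)$.

The polarizations make the Lie algebras Hermitian spaces. The orthogonal projection onto the image of a real homomorphism $\chi$ is a real polynomial in $\chi\chi^*$. Hence there is a real endomorphism $q$ of $G'$ with kernel $\psi(B)$. Then $q\psi$ factors through $G/B$, and we call the resulting map \emph{$\psi$ modulo $B$}. The orthogonal projection onto the Lie algebra of an abelian subvariety is rational.

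For a complex subvariety $W\subset G$ we view the tangent spaces $T_wW$ inside $\Lie G$, and we denote by $r(\psi,W)$ the rank of $\psi$ on $T_wW$ at a general point. The class $\psi^*M_{G'}$ is represented by a semipositive form. Therefore its $j$-th power meets a complementary power of an ample class positively on $W$ if and only if $j\le r(\psi,W)$. For $m\ge2$ we define the \emph{difference map} on $G^m$ by
\[\psi^{[m]}(u_1,\dots,u_m)=(\psi u_2-\psi u_1,\dots,\psi u_m-\psi u_1).\]

\subsection{Ax's theorem on a product}
We use Ax's theorem \cite[Corollary 1]{Ax} in the following form. Let $\mathcal L$ be a germ of a complex submanifold of $G$ whose tangent spaces lie in a subspace $U\subset\Lie G$. If $Y$ is its Zariski closure and $H$ is the abelian subvariety generated by $Y-Y$, then
\begin{equation}\label{ax}
\dim Y-\dim\mathcal L\ge\dim H-\dim(U\cap\Lie H).
\end{equation}

\begin{lem}\label{axlem}
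Let $W=\prod W_i$ be a product of complex subvarieties of $G=\prod G_i$, and $\psi$ a real homomorphism on $G$. There is a product $B=\prod B_i$ of abelian subvarieties with the following properties, where $W'$ is the image of $W$ in $G/B$ and $\psi'$ is $\psi$ modulo $B$.
\begin{enumerate}
\item[(a)] $r(\psi,W)=\dim\psi(B)+\dim W'$.
\item[(b)] $r(\psi'^{[m]},W'^m)=m\dim W'$ for all large $m$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $W^\circ$ be the Zariski open set of smooth points where $\psi$ has maximal rank on $W$. Put $\mathfrak s=\bigcap_{w\in W^\circ}\psi(T_wW)$, and let $\chi$ be $\psi$ followed by the quotient by $\mathfrak s$. Let $B$ be the largest product of abelian subvarieties with $\chi(B)=0$. We claim that, for general $w$,
\begin{equation}\label{kernel}
T_wW\cap\ker\chi=T_wW\cap\Lie B.
\end{equation}

A tuple $t=(t_i)$ of non-zero complex numbers acts on $\bigoplus\Lie G_i$. It preserves $\Lie B$ and each $T_wW$. For an abelian subvariety $H$, the spaces $t\Lie H$ span the Lie algebra of the product of the projections of $H$. So if $H\not\subset B$, the condition $\chi t(H)=0$ defines a proper closed set of $t$. There are only countably many $H$, and we fix $t$ outside all these sets. Then for each $H\not\subset B$ the condition
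\begin{equation}\label{closedcond}
\psi t(H)\subset\psi(T_wW)
\end{equation}
defines a proper closed subset of $W^\circ$. We take $w$ outside all of these.

The map $\chi t$ has constant rank on $W^\circ$, so its kernel defines a foliation. Let $\mathcal L$ be the leaf at $w$, and let $Y$ and $H$ be as in \eqref{ax}. At a general point $y\in Y$, the rank of $\chi t$ on $T_yY$ is at least $\dim Y-\dim\mathcal L\ge\dim\chi t(H)$. Hence $\chi t(H)=\chi t(T_yY)\subset\chi(T_yW)$. So \eqref{closedcond} holds at $y$, and therefore on $Y\cap W^\circ$, which contains $w$. It follows that $H\subset B$. Thus $t^{-1}(T_wW\cap\ker\chi)=T_w\mathcal L$ lies in $\Lie B$, which proves \eqref{kernel}.

By \eqref{kernel} we have $\mathfrak s=\psi(T_wW\cap\Lie B)\subset\psi(B)\subset\mathfrak s$, and $\chi$ has rank $\dim W'$ on $W$. This gives (a). If $m$ is large and $w_1,\dots,w_m$ are general, then $\bigcap_j\psi(T_{w_j}W)=\mathfrak s$. So tangent vectors $u_j$ at $w_j$ with $\chi u_1=\dots=\chi u_m$ lie in $\ker\chi$, hence in $\Lie B$. This gives (b).
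\end{proof}

\subsection{Sections of line bundles}
In this subsection $Y$ is a normal projective variety of dimension $e\ge1$ over a number field. For nef $\QQ$-line bundles we have Siu's inequality $\vol(P-N)\ge P^e-eP^{e-1}N$. We also need a variant.

\begin{lem}\label{count}
Let $P$ be nef and let $E_1,\dots,E_m$ be effective Cartier divisors, no two with a common component. Suppose that $N_j$ and $N_j+E_j$ are globally generated. Then for rational $t_j>0$,
\[\vol\Big(P-\sum t_jE_j\Big)\ge P^e-e\sum t_j\,(P+t_jN_j)^{e-1}E_j.\]
\end{lem}

\begin{proof}
Let $\ell$ be large and divisible. Vanishing on $\ell t_jE_j$ imposes at most $\sum_{0\le a<\ell t_j}h^0(E_j,\ell P-aE_j)$ conditions on the sections of $\ell P$. Since $\ell t_jN_j+aE_j$ is globally generated, each term is at most $h^0(E_j,\ell(P+t_jN_j))$. Asymptotic Riemann--Roch for nef bundles concludes the proof.
\end{proof}

We use $\QQ$-line bundles with adelic metrics in the sense of Zhang \cite{Zh1}. Heights, arithmetic intersection numbers and sums over places are normalized by the degree of the ground field. A metrized bundle is \emph{nef} if it is a uniform limit of nef models. A \emph{small section} of $\ov D$ is a non-zero section of a positive multiple, defined over the ground field, of norm at most $1$ at every place. If $\ov D$ is nef or has a small section, it meets every product of nef bundles non-negatively. We write $\ov D+c$ for $\ov D$ with its archimedean metrics rescaled so that heights increase by $c$. Symmetric bundles on abelian varieties carry their canonical metrics. These depend linearly on the bundle, and they are nef when the bundle is.

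The next two theorems are proved for models in the references, and they pass to uniform limits. The first is Yuan's inequality \cite[Theorem 2.2]{Yu} combined with Minkowski's theorem.

\begin{thm}\label{yuan}
Let $\ov P,\ov N$ be nef, with $P-N$ big. Then $\ov P-\ov N+c$ has a small section as soon as
\[c>-\frac{\ov P^{e+1}-(e+1)\ov P^e\,\ov N}{(e+1)\vol(P-N)}.\]
\end{thm}

The second follows from the arithmetic Diskant inequality \cite[Theorem A]{Ik} and the bounds $V_1\le\ov P_1^e\ov P_2\le V_2$.

\begin{thm}\label{ikoma}
Let $\ov P_1,\ov P_2$ be nef with $V_i=\ov P_i^{e+1}>0$, and let $\ov P_2-\ov P_1$ have a small section. Then $\ov P_1-s\ov P_2$ has a small section for every rational
\[s<(V_1/V_2)^{1/e}-(1-V_1/V_2)^{1/(e+1)}.\]
\end{thm}

\subsection{The product theorem}
Consider a section of a line bundle at a smooth point of a product of $k$ varieties. Its \emph{index} with respect to $(q_1,\dots,q_k)$ is the least value of $\sum|\kappa_i|/q_i$ over the monomials $u_1^{\kappa_1}\cdots u_k^{\kappa_k}$ of its Taylor expansion, where $u_i$ is a system of local coordinates on the $i$-th factor. We use Faltings' product theorem in the version of Evertse \cite[Corollary]{Ev}, which bounds the field of definition.

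\begin{thm}\label{product}
For $d_1,\dots,d_k\ge1$ and $\iota>0$ there is a constant $c$ with the following property. Let $F\ne0$ be a form on $\prod\PP^{d_i}$ over a number field $K'$, of multidegree $(q_i)$ with $q_i\ge cq_{i+1}$. Suppose that $F$ has index at least $\iota$ at $(z_1,\dots,z_k)$ with respect to $(q_i)$. Then some $z_i$ is a zero of a non-zero form of degree at most $c$ and height at most $c(q_1+h(F))/q_i$, defined over an extension of $K'$ of degree at most $c$.
\end{thm}

In \cite{Ev} one finds a proper subvariety through $z_i$ with these bounds, and its Chow form provides the equation. The case $k=1$ follows from the case $k=2$, applied to $F(X)^aF(X')$ at $(z_1,z_1)$ with $a$ a large constant.

\subsection{Weighted points and their loci}\label{loci}
To avoid repeated extraction of subsequences, we fix a non-principal ultrafilter on a countable set $I$. Limits, the symbols $O$, $o$, $\ll$ and the words \emph{almost all} refer to it, and we usually omit the index $n\in I$. Sequences of algebraic numbers, up to equality for almost all $n$, form an algebraically closed field $\KK\supset\Qb$. A sequence of points of a variety is thus a $\KK$-point.

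A \emph{weighted point} of $G=\prod G_i$ is a point $p=(p_i)\in G(\KK)$, together with sequences of rational numbers $a_i\in(0,1]$, such that the \emph{weights} $w_i=a_i^2$ satisfy
\[w_{i+1}/w_i\to0,\qquad w_i\hh(p_i)=O(1).\]
We write $a$ for the rational endomorphism of $G$ which acts as $a_i$ on $G_i$. We attach subfields $F_i\subset\KK$ to the weights in one of two ways.
\begin{enumerate}
\item[(I)] $F_i=\{\xi : [\QQ(\xi):\QQ]=O(1)\text{ and }w_ih(\xi)=O(1)\}$.
\item[(II)] $F_i=\{\xi : w_ih(\xi)\to0\}$. This is used only when all weights tend to $0$.
\end{enumerate}
These fields are algebraically closed and contain $\Qb$. We call a real sequence \emph{minor} if it is bounded in case (I), and if it tends to $0$ in case (II). The \emph{locus} $W_i$ of $p_i$ is the smallest closed subset of $G_i$ defined over $F_i$ which contains $p_i$. We put
\[W=\prod W_i,\qquad d_i=\dim W_i,\qquad e=\sum d_i,\qquad\Pi=\prod w_i^{d_i}.\]
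Note that $d_i$ is the transcendence degree of $F_i(p_i)$ over $F_i$, and that the locus of the image of $p_i$ in a quotient is the image of $W_i$.

The variety $W_i$ is defined over a subfield of $F_i$ which is the function field of a projective variety $T_i$ over $\Qb$. Embedding this field in $\CC$, we may regard $W_i$ as a complex variety. A \emph{model} of $W_i$ is a projective variety $\cW_i$ with morphisms $f_i\colon\cW_i\to G_i$ and $g_i\colon\cW_i\to T_i$, such that $f_i$ maps the generic fibre of $g_i$ birationally onto $W_i$. By Abramovich and Karu \cite[Theorem 2.1, Proposition 4.4, Remark 4.5]{AK}, every model is dominated, after modifying $T_i$, by one in which $T_i$ is smooth, $\cW_i$ is normal and $\QQ$-factorial, and $g_i$ is flat. We only use such models.

The point $p_i$ lifts to a $\KK$-point of $\cW_i$, still called $p_i$, which is generic over $\Qb$. Put $\xi_i=g_i(p_i)$. Then $w_i(1+h(\xi_i))$ is minor, and $p_i$ has height $O(1/w_i)$ on $\cW_i$. Let $K$ be a number field over which all fixed data are defined. We put $Y_i=g_i^{-1}(\xi_i)$ and $Y=\prod Y_i$. This is a sequence of normal varieties of dimension $e$ over the number fields $K(\xi)$. Volumes, intersection numbers and small sections are taken on $Y$.

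By the theory of the Deligne pairing \cite[Chapter 4]{YZ}, fixed metrized bundles on $\cW_i$ which are differences of nef ones satisfy
\begin{equation}\label{deligne}
\ov D_0\cdots\ov D_{d_i}\cdot Y_i=h_{g_{i*}(D_0\cdots D_{d_i})}(\xi_i)+O(1).
\end{equation}
We also use the K\"unneth formula \cite[\S2.3]{BGS}. A product of $e+1$ metrized bundles, each pulled back from one factor of $Y$, vanishes unless one factor $Y_i$ receives $d_i+1$ of them and each other $Y_j$ receives $d_j$. In that case it is the arithmetic number on $Y_i$ times the geometric numbers on the $Y_j$.

We choose a very ample bundle with a nef metric $\ov L_i$ on each $\cW_i$, and put $\ov L=\sum w_i\ov L_i$. Whenever a fixed difference $\ov D$ of nef bundles on $\cW_i$ occurs, for example $f_i^*\ov M_{G_i}$, we take $\ov L_i$ so large that $\ov L_i\pm\ov D$ are nef. A sequence $\ov D$ of metrized bundles on $\prod\cW_i$ is \emph{moderate} if it is a combination of finitely many fixed ones with bounded rational coefficients, and $b\ov L-\ov D$ is nef for some constant $b$. By \eqref{deligne} and the K\"unneth formula, moderate nef bundles satisfy
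\begin{equation}\label{minor}
0\le\ov D_0\cdots\ov D_e\ll\ov L^{e+1}\ll\Pi\sum w_i(1+h(\xi_i)),
\end{equation}
and the last sum is minor.

For a real homomorphism $\psi\colon G\to G'$ we choose rational $\psi_n\to\psi$, and we call $\ov\Psi=(\psi_na)^*\ov M_{G'}$ the \emph{bundle of $\psi$}. It is nef and moderate, and $\lim h_{\ov\Psi}(p)=\lim\hh(\psi ap)$. Geometric intersection numbers are homogeneous in the weights, as one sees by decomposing forms according to their degree on each factor. Precisely, a product of $e$ classes, each equal to $\Psi$ or to $w_i$ times a fixed class on $\cW_i$, is equal to $(c+o(1))\Pi$. Here $c$ is the same product on the complex fibres, with $\psi$ in place of $\psi_n$ and all weights equal to $1$.

\subsection{The height inequality}
The following proposition holds in both cases (I) and (II).

\begin{propo}\label{key}
Let $e\ge1$, let $\ov D$ be moderate and $c$ minor. If $\ov D+c$ has a small section on $Y$, then $\lim(h_{\ov D}(p)+c)\ge0$.

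In particular, if $\ov P,\ov N$ are moderate and nef and $\vol(P-N)\gg\Pi$, then
\begin{equation}\label{keyineq}
\lim h_{\ov P-\ov N}(p)\ge\lim\frac{\ov P^{e+1}-(e+1)\ov P^e\,\ov N}{(e+1)\vol(P-N)},
\end{equation}
and in case \textup{(II)} the right hand side is $0$.
\end{propo}

\begin{proof}
The second part follows from the first by Theorem \ref{yuan} and \eqref{minor}. For the first, choose $d_i+1$ sections of $L_i$ over $K$ without common zero on the generic fibre of $g_i$. They give a finite map $\pi_i\colon Y_i\to\PP^{d_i}$. Since $p_i$ is generic, $\pi_i$ is \'etale at $p_i$, and the affine coordinates $t_i$ of $\pi_i$ take values at $p_i$ which are algebraically independent over $F_i$. Put $\pi=\prod\pi_i$. Let $s$ be a section of $\ell(\ov D+c)$ of norm at most $1$, and let $\iota$ be its index at $p$ with respect to $(\ell w_i)$. This number does not change when $s$ is replaced by a power.

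\emph{Step 1: $\iota\to0$.} Let $w$ be the largest weight, and let $b$ be an integer such that $(b-1)\ov L-\ov D$ is nef. By Theorem \ref{yuan} with $\ov N=0$, the bundle $b\ov L-\ov D+w$ has a small section. After taking powers we multiply it by $s$. We obtain a section $s'\neq0$ of $\ell bL$, of index at least $\iota$, such that $\ell^{-1}\sum_v\log\sup\|s'\|_v$ is at most minor.

The norm of $s'$ along $\pi$ is a form $F\ne0$ over $K(\xi)$ of multidegree $q_i=\ell bw_i\deg\pi$. Since $Y$ is normal, $s'$ divides $\pi^*F$. So $F$ has index at least $\iota/(b\deg\pi)$ at $\pi(p)$ with respect to $(q_i)$.

The homogeneous coordinates of $Y_i$ satisfy monic equations over those of $\PP^{d_i}$, whose coefficients are fixed rational functions of $\xi_i$. Hence on $Y_i$ the logarithms of the metric of $\ov L_i$ and of the pull-back of the maximum metric differ by at most $c_{i,v}$, where $\sum_vc_{i,v}\ll1+h(\xi_i)$. The coefficients of $F$ are bounded by its supremum on the unit polydisc. Therefore $h(F)/\ell$ is minor.

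Suppose that $\iota\not\to0$. We omit the factors $\PP^0$ and apply Theorem \ref{product}. For some $i$ it gives a polynomial relation of bounded degree for $t_i(p_i)$. We make one coefficient equal to $1$. Then the coefficients have bounded degree over $K(\xi)$, and their heights multiplied by $w_i$ are $O(w+h(F)/\ell)$, which is minor. So they lie in $F_i$, a contradiction.

\emph{Step 2: local estimates.} Fix $\delta>0$. There are $\rho_v\in(0,1]$ and $\delta_v\ge0$, equal to $1$ and $0$ for all but finitely many places $v$ of $K$, with $\sum_v\delta_v\le\delta$ and the following property. On every open ball of radius $\rho_v$ in $\prod\cW_i(\CC_v)$, each of the fixed bundles composing $\ov D$ has a trivialization whose logarithmic norm varies by at most $\delta_v$. Indeed, this is clear for model metrics at finite places, it passes to uniform limits, and at infinite places it is uniform continuity.

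Let $z$ be an affine coordinate on $\cW_i$, and put $u_i=t_i-t_i(p_i)$ and $y=z-z(p_i)$. The minimal equation of $z$ over $K(\xi_i,t_i)$ has a simple root at $p_i$. So it can be written as
\[y=\sum_{(\alpha,j)\ne(0,0),(0,1)}q_{\alpha j}\,u_i^\alpha y^j,\]
where the finitely many $q_{\alpha j}$ are fixed rational functions of $p_i$. Let $R_v\ge1$ be the maximum of $1$ and their absolute values, for all $z$. Then $\sum_v\log R_v\ll1/w_i$. By successive approximation, $y$ is analytic and smaller than $\rho_v$ on the polydisc $|u_i|_v<r_{i,v}=c_v\rho_vR_v^{-2}$. Here $c_v=1$ at finite places, and $c_v$ is a positive constant at infinite places. Thus $\sum_v\log(1/r_{i,v})\le C_\delta/w_i$.

Let $\kappa$ be an exponent which realizes the index of $s$. All coefficients of $s$ with componentwise smaller exponent vanish. So the coefficient of $u^\kappa$ is a well defined non-zero element $s_\kappa$ of the fibre of $\ell D$ at $p$. Cauchy's inequality on the above polydiscs gives
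\[\log\|s_\kappa\|_v\le O(\ell\delta_v)+\sum_i|\kappa_i|\log(1/r_{i,v}).\]
Summing over $v$ and dividing by $\ell$, we get $-(h_{\ov D}(p)+c)\le O(\delta)+C_\delta\iota$. Since $\iota\to0$ and $\delta$ is arbitrary, the proposition follows.
\end{proof}

\section{Proof of the main theorem}

A \emph{configuration} is a weighted point $p=(p_0,\dots,p_k)$ of $G=G_0\times\dots\times G_k$ with $w_0=1$, together with a real homomorphism $\psi$ on $G$ such that
\[\hh(\psi ap)\to0.\]
We attach to it the following data.
\begin{itemize}
\item $X_i$ is the smallest closed subset of $G_i$ over $\Qb$ containing $p_i$, and $X=\prod X_i$.
\item $A_0$ is the abelian subvariety generated by $X_0-X_0$.
\item For $i\ge1$, $A_i$ is the smallest abelian subvariety with $w_i\hh(p_i\bmod A_i)\to0$. It exists because $G_i/(B\cap B')^0\to G_i/B\times G_i/B'$ is finite for all $B,B'$.
\item $A_*=\prod A_i$ and $\rho=r(\psi,X+A_*)$.
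\end{itemize}
We say that $p$ is \emph{close} to a closed subscheme $Z\subset G_k$ if $k\ge1$ and $w_kh_Z(p_k)\not\to0$. This includes the case $p_k\in Z$.

\begin{propo}\label{config}
For every configuration:
\begin{enumerate}
\item[(a)] $\dim X\ge\rho$;
\item[(b)] if $p$ is close to $Z$, then $\dim Z+\sum_{i<k}\dim X_i\ge\rho-1$.
\end{enumerate}
\end{propo}

If $p_k\in Z$, then $X_k\subset Z$ and (b) follows from (a). So we always assume $p_k\notin Z$ when proving (b). We first show that the proposition is sufficient.

\begin{proof}[Proof of Theorem \ref{main}]
There are countably many proper algebraic subgroups. So if (i) or (ii) fails, there is a point $x\in A(\KK)$ lying in none of them such that
\[x_n\in H_n+y_n,\qquad\codim H_n\ge c,\qquad\hh(y_n)\to0,\]
where the $H_n$ are algebraic subgroups. In case (i) we have $c=d+1$ and $x\in Z$. In case (ii) we have $c=d+2$ and $h_Z(x)-\epsilon\hh(x)\to+\infty$.

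We build a configuration, numbering the steps downwards so that the last has index $0$. Start with $G_k=A$ and $p_k=x$. If $\hh(p_i)$ is bounded, we stop. Otherwise we put $a_i=1/\lceil\hh(p_i)^{1/2}\rceil$. Then $A_i\ne0$, and we define $\theta_i\colon G_i\to G_{i-1}=G_i/A_i$ and $p_{i-1}=\theta_ip_i$. With $a_0=1$ this is a weighted point, and $\hh(\theta_ia_ip_i)\to0$.

Put $A^\sharp=G_0\times A_1\times\dots\times A_k$. Let $u\colon G\to A^\sharp$ be the identity on $G_0$ and the orthogonal projection $G_i\to A_i$ for $i\geq1$. The rule $x\mapsto uap$ is an invertible element of $\Hom(A,A^\sharp)\otimes\QQ$ of bounded norm. Let $\phi_n$ be the orthogonal projection of $A^\sharp$ whose kernel is the image of $\Lie H_n$. Its limit $\phi$ is a projection of rank at least $c$, and $\hh(\phi uap)\to0$. So $\psi=(\phi u,\theta_1,\dots,\theta_k)$ defines a configuration.

We claim that $\phi u(A_*)$ is the whole image of $\phi$. Let $q$ be a real endomorphism with kernel $\phi u(A_*)$. Then $q\phi$ factors through a real homomorphism $\chi$ on $G_0/A_0$. The image of $p_0$ there is a fixed point $\gamma$, so $\chi\gamma=0$. Since $\gamma$ lies in no proper algebraic subgroup, evaluation at $\gamma$ is injective on rational homomorphisms, and it stays injective after tensoring with $\RR$. Hence $q\phi=0$, as claimed.

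The map $(\theta_1,\dots,\theta_k)$ kills $A_*$ and has rank $\sum_{i<k}\dim X_i$ on $X+A_*$. Therefore
\[\rho\ge c+\sum_{i<k}\dim X_i.\]
If $x\in Z$, then (a) gives $d\ge\dim X_k\ge c$, which is false. Otherwise we are in case (ii), and $\hh(x)\to\infty$ because $h_Z\ll\hh+1$. So $p$ is close to $Z$, and (b) gives $d\ge c-1=d+1$, which is false as well.
\end{proof}

We prove Proposition \ref{config} in three steps. First we treat the case in which $X_0$ is a point. Then we find, in general, a quotient in which $X_0$ becomes a point. Finally we compare $Z$ with its image in that quotient.

The first two steps use the following \emph{$m$-th power} of a configuration. We give $I^m$ the ultrafilter for which limits are the iterated limits $\lim_{n_1}\cdots\lim_{n_m}$. A superscript $(j)$ means that a sequence is evaluated at $n_j$. Then $w_1^{(j+1)}/w_k^{(j)}\to0$. So the $p_i^{(j)}$ with $i\ge1$, ordered first by $j$ and then by $i$, form a weighted point.

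The model $\cW_i$ is also a model for the locus of $p_i^{(j)}$. Indeed, suppose that some fixed functions of $p_i^{(j)}$ become algebraically dependent over the new field. Choosing for each $n_j$ a relation of almost least height, with the same bounds on degrees, we see that they were already dependent over $F_i$. This remains true if the $p^{(j)}$ are replaced by arbitrary conjugates over $K$.

We denote by $\ov\Phi$ the bundle of $\psi^{[m]}$, formed with the same rational approximation of $\psi$ in every slot. Its height at $(p^{(1)},\dots,p^{(m)})$ tends to $0$. When we work on the power, the symbols $\ov L$, $e$ and $\Pi$ refer to it.

\subsection{Large height}

\begin{propo}\label{large}
Proposition \ref{config} holds if $X_0$ is a point.
\end{propo}

\begin{proof}
Here $A_0=0$, and we may assume $k\ge1$. The fixed point $p_0$ cancels in the difference map. So we omit the index $0$ and take loci as in case (II). Since $p_i\bmod A_i$ is defined over $F_i$, the locus $W_i$ lies in a translate of $A_i$. Put $s=\dim\psi(A_*)$, and let $b_i$ be the dimension of the image of $X_i$ in $G_i/A_i$. Counting transcendence degrees and ranks, we have
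\begin{equation}\label{dims}
\dim X_i\ge d_i+b_i,\qquad\rho\le s+\sum b_i.
\end{equation}

We first prove that
\begin{equation}\label{onto}
r(\psi,W)=s.
\end{equation}
Take $B$, $W'$, $\psi'$ and $m$ as in Lemma \ref{axlem}, and let $p'$ be the image of $p$. Suppose that $\dim W'>0$. On the $m$-th power of $p'$ we have $\Phi^e\gg\Pi$. By Siu's inequality, $\vol(b\Phi-L)\gg\Pi$ for a large constant $b$. Then \eqref{keyineq} gives $\lim h_{\ov L}\le b\lim h_{\ov\Phi}=0$. So every $p_i'$ is defined over $F_i$, contrary to $\dim W'>0$. Hence $W'$ is a point. This means that $A_*\subset B$, and so $r(\psi,W)=\dim\psi(B)\ge s$. The opposite inequality is clear. Now \eqref{onto} gives $\sum d_i\ge s$, and (a) follows from \eqref{dims}.

We turn to (b). Note that $d_k>0$, because $w_k\hh(p_k)\not\to0$. If $Z\cap W_k$ is not empty, then $\dim Z\ge\dim(Z\cap W_k)+b_k$, because $W_k$ lies above a point of $G_k/A_k$ of transcendence degree $b_k$ over $\Qb$. By \eqref{dims} it is therefore enough to reach a contradiction from
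\begin{equation}\label{thin}
Z\cap W_k=\emptyset\qquad\text{or}\qquad\dim(Z\cap W_k)+\sum_{i<k}d_i\le s-2.
\end{equation}

We choose $\cW_k$ so that $E=f_k^{-1}Z$ is a Cartier divisor, and we give it a model metric. Fix a rational $\delta>0$. We claim that, for suitable constants $m$ and $b$, on the $m$-th power we have
\begin{equation}\label{big}
\vol\Big(b\Phi+\delta L-\sum_jw_k^{(j)}E^{(j)}\Big)\gg\Pi.
\end{equation}
This bundle is a difference of moderate nef ones, with negative part $\sum_jw_k^{(j)}(\ov L_k+\ov E)^{(j)}$. So \eqref{big} and \eqref{keyineq} give
\[m\lim w_kh_Z(p_k)\le m\delta\lim\sum_iw_ih_{\ov L_i}(p_i).\]
For small $\delta$ this contradicts the closeness of $p$ to $Z$.

It remains to prove \eqref{big}. By homogeneity we may compute on $Y^m$, where $Y$ now denotes the product of the complex fibres of the $\cW_i$. Let $\lambda$ be a Fubini--Study form on $Y$ in the class $\sum L_i$, and put $\Lambda=\sum_j\lambda^{(j)}$. Orthonormal coordinates on $\psi(A_*)$ give holomorphic $1$-forms $dz_1,\dots,dz_s$ on $Y$. For a holomorphic $q$-form $\Theta$ we write $|\Theta|^2=i^{q^2}\Theta\wedge\ov\Theta$. Put
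\[dz=dz_1\wedge\dots\wedge dz_s,\qquad\Theta=\bigwedge_{l=1}^s\bigwedge_{j=2}^m\big(dz_l^{(j)}-dz_l^{(1)}\big).\]
With $N=(m-1)s$, the class $\Phi^N/N!$ is represented by $|\Theta|^2$, and higher powers of $\Phi$ vanish. The form $|\Theta|^2$ is symmetric in the $m$ factors. We apply Lemma \ref{count} with $P=b\Phi+\delta L$ and $N_j=L_k^{(j)}$, and look at the coefficient of $b^N$. We see that \eqref{big} holds for large $b$ provided that $I_m>mJ_m$, where
\[I_m=\int_{Y^m}|\Theta|^2\wedge e^{\delta\Lambda},\qquad J_m=\int_{E|_Y\times Y^{m-1}}|\Theta|^2\wedge e^{\lambda^{(1)}+\delta\Lambda}.\]
By \eqref{onto}, the number $v=\int_Y|dz|^2\wedge e^{\delta\lambda}$ is positive. In the two estimates below, the constants do not depend on $m$.

Put $\omega=\sum_l|dz_l|^2$, and write $\delta\lambda=c\omega+\lambda'$ with $c>0$ and $\lambda'\ge0$. The form $\sum_j\omega^{(j)}$ restricts to $m\omega$ on the diagonal of $(\CC^s)^m$. Hence
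\[|\Theta|^2\wedge\frac1{s!}\Big(\sum_j\omega^{(j)}\Big)^s=m^s\bigwedge_j|dz^{(j)}|^2.\]
Moreover $|dz|^2\wedge e^{\lambda'}=|dz|^2\wedge e^{\delta\lambda}$. Therefore $I_m\ge(cm)^sv^m$.

For $J_m$ we expand $\Theta=\sum_\sigma\pm\Theta_\sigma$. Here $\sigma$ runs over the maps $\{1,\dots,s\}\to\{1,\dots,m\}$, and $\Theta_\sigma$ is the wedge of all $dz_l^{(j)}$ with $j\neq\sigma(l)$. The contribution of $\Theta_\sigma\wedge\ov\Theta_\tau$ is a product of $m$ integrals, one for each $j$. For reasons of type it vanishes unless $\#\sigma^{-1}(j)=\#\tau^{-1}(j)$ for all $j$. By \eqref{thin}, any wedge of $s-1$ of the $dz_l$ vanishes on $E|_Y$, so we also need $\#\sigma^{-1}(1)\ge2$. This leaves $O(m^{s-2})$ pairs $(\sigma,\tau)$. In each of them, all but at most $s$ of the integrals have absolute value $v$, and the others are bounded. Thus $J_m\ll m^{s-2}v^m$, and $I_m>mJ_m$ for large $m$.
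\end{proof}

\subsection{Bounded height}
From now on the configuration is arbitrary, and we take loci as in case (I). By Northcott's theorem $F_0=\Qb$, so $W_0=X_0$. Let $B$ be given by Lemma \ref{axlem}. The image $p'$ of $p$ in $G/B$, together with $\psi'$, is again a configuration. We mark its data with a prime.

\begin{propo}\label{bounded}
The variety $X_0'$ is a point.
\end{propo}

\begin{proof}
We replace $p$ by $p'$ and drop the primes. So $\psi^{[m]}$ has rank $m\dim W$ on $W^m$ for some $m\ge2$. Suppose that $d_0>0$. We take $K\subset\CC$ not real. Let $\mu_n$ be the uniform probability measure on the conjugates over $K$ of the $n$-th term of $p_0$, and let $\mu$ be its weak limit on $X_0(\CC)$.

Let $f\ge0$ be a smooth function on $G_0^m(\CC)$. In the $m$-th power we replace each $p^{(j)}$ by a conjugate over $K$. We choose these so that the mean of $f$ over the Galois orbit of $q=(p_0^{(1)},\dots,p_0^{(m)})$ is at least $\int f\,d\mu_{n_1}\cdots d\mu_{n_m}$. The latter tends to $\int f\,d\mu^m$.

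The point $q$ is generic in $X_0^m$. Indeed, let $S\subset X_0^m$ be a proper closed subset. For almost all $n_1$, the fibres of $S$ above the finitely many conjugates of $p_0^{(1)}$ are proper closed subsets of $X_0^{m-1}$, and we repeat the argument with these. So $q$, with weight $1$ and followed by the $p_i^{(j)}$ for $i\geq1$, is a weighted point on which $\Phi^e\gg\Pi$.

Let $\ov{\mathcal O}(f)$ be the trivial bundle with $-\log\|1\|=f$ at the place $K\subset\CC$, and with trivial metrics elsewhere. For a small rational $\beta>0$ we apply \eqref{keyineq} to
\[\ov P=\ov\Phi+\beta\big(\ov L-\ov{\mathcal O}(f)\big),\qquad\ov N=\beta\ov L.\]
By \eqref{minor} and $\ov\Phi^{e+1}\ge0$, the numerator is at least $-(e+1)\beta\,\ov\Phi^e\ov{\mathcal O}(f)-O(\beta^2\Pi)$. We use $h_{\ov\Phi}\to0$, divide by $\beta$ and let $\beta\to0$. This gives
\begin{equation}\label{equi}
\lim h_{\ov{\mathcal O}(f)}(q)\le\lim\ov\Phi^e\,\ov{\mathcal O}(f)\big/\Phi^e.
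\end{equation}

Let $\omega$ be the pull-back of an invariant K\"ahler form under the map $(u_j)\mapsto(u_j-u_1)$ on $G_0^m$. The map $\psi^{[m]}$ depends on the variables in $G_0^m$ only through these differences. Hence
\[c_1(\ov\Phi)\ll\omega+\sum_{i\ge1}\sum_jw_i^{(j)}c_1(\ov M_{G_i})^{(j)}.\]
So $\ov\Phi^e\ov{\mathcal O}(f)\ll\Pi\int_{X_0^m}f\omega^{md_0}$, with a constant independent of $f$. By \eqref{equi}, there is a constant $C$ with
\[\mu^m\le C\,\omega^{md_0}\quad\text{as measures on }X_0^m(\CC).\]

In particular $\mu$ gives no mass to the singular locus. So it gives positive mass to some compact coordinate cube in the smooth locus. Cut this cube into $N$ equal cubes $Q$. H\"older's inequality gives $\sum_Q\mu(Q)^m\gg N^{1-m}$. On the other hand, $\omega$ is degenerate along the diagonal of $X_0^m$. So the continuous density of $\omega^{md_0}$ vanishes there, and $\sum_Q\int_{Q^m}\omega^{md_0}=o(N^{1-m})$ as $N\to\infty$. This is a contradiction.
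\end{proof}

\subsection{Passing to the quotient}
Suppose that $p$ is close to $Z$ and $p_k\notin Z$. We choose $\cW_k$ so that $f_k^{-1}Z$ is a Cartier divisor. Since $\cW_k$ is $\QQ$-factorial, there is an effective Cartier divisor $E$, with irreducible support contained in $f_k^{-1}Z$, such that $w_kh_E(p_k)\not\to0$. Let $Z_E$ be the image of this support in $G_k\times T_k$.

\begin{propo}\label{divisor}
With $r=r(\psi,W)$ and $d_<=\sum_{i<k}d_i$, we have
\[\dim Z_E-\dim T_k+d_<\ge r-1.\]
\end{propo}

\begin{proof}
If $d_k=0$, then $g_k$ is finite and the left hand side is $e-1\ge r-1$. So let $d_k>0$, and suppose that $\dim Z_E-\dim T_k\le r-d_<-2$. We give $E$ a model metric for which its canonical section is small. Put $\ov M=\sum w_i\ov M_{G_i}$. We first show that
\begin{equation}\label{vanish}
w_k\ov E\cdot\ov M^r\cdot\ov L^{e-r}=o(\Pi).
\end{equation}

We expand by the K\"unneth formula. Consider first a term in which $Y_k$ receives $d_k$ bundles. At least $r-d_<-1>\dim Z_E-\dim T_k$ of them are $M_{G_k}$. The image of $E\cap Y_k$ in $G_k$ is empty or has dimension $\dim Z_E-\dim T_k$. So the term is zero.

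Consider next a term in which $Y_k$ receives $d_k+1$ bundles. At least $r-d_<\ge\dim Z_E-\dim T_k+2$ of them are $M_{G_k}$. Cutting $Z_E$ by that many general hypersurfaces of $G_k$ leaves dimension at most $\dim T_k-2$. So the divisor class on $T_k$ in \eqref{deligne} is zero, the arithmetic number on $Y_k$ is bounded, and the term is $O(w_k\Pi)$. Since $w_k\to0$, this proves \eqref{vanish}.

Let $\ov\Psi$ be the bundle of $\psi$. For a constant $b$, both $b\ov M-\ov\Psi$ and $b\ov L-\ov\Psi$ are nef. So $w_k\ov E\,\ov\Psi^j\ov L^{e-j}$ is $o(\Pi)$ for $j\ge r$, by \eqref{vanish}. It is $O(\Pi)$ for all $j$, by \eqref{minor}. For a small rational $\delta>0$ we consider the nef bundles
\[\ov P_2=\ov\Psi+\delta\ov L,\qquad\ov P_1=\ov P_2-\delta w_k\ov E,\]
and put $V_i=\ov P_i^{e+1}$. With a constant $C$ independent of $\delta$,
\[V_2-V_1\le(e+1)\,\delta w_k\ov E\,(\ov\Psi+2\delta\ov L)^e\le\big(C\delta^{e+2-r}+o(1)\big)\Pi.\]
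We may assume that $\ov L_0-1$ is nef. Since $w_0=1$, the bundle $\ov P_2-\delta$ is then nef, and
\[V_2\ge\delta P_2^e\ge\delta^{e+1-r}\Psi^rL^{e-r}\gg\delta^{e+1-r}\Pi.\]
Thus $V_1/V_2\ge1-O(\delta)$ for almost all $n$.

Let $\eta>0$ be rational. By Theorem \ref{ikoma}, for $\delta$ small enough the moderate bundle
\[\ov P_1-(1-\eta)\ov P_2=\eta\ov\Psi+\delta\big(\eta\ov L-w_k\ov E\big)\]
has a small section. Proposition \ref{key} gives $\lim w_kh_{\ov E}(p_k)\le\eta\lim h_{\ov L}(p)$. As $\eta$ is arbitrary, this contradicts the choice of $E$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{config}]
By Propositions \ref{bounded} and \ref{large}, the statement holds for $p'$. Put $s=\dim\psi(B)$, so that $r=s+\sum d_i'$ by Lemma \ref{axlem}. Each $A_i'$ is the image of $A_i$, and therefore
\[\rho\le s+\rho'.\]
The transcendence degree of $p_i$ over $\Qb(p_i')$ is at least that over $F_i(p_i')$. Hence
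\begin{equation}\label{fibres}
\dim X_i-\dim X_i'\ge d_i-d_i'.
\end{equation}
Since $\sum d_i\ge r$, we get $\dim X\ge s+\dim X'\ge s+\rho'\ge\rho$. This is (a).

For (b), let $Z_E'$ be the image of $Z_E$ in $(G_k/B_k)\times T_k$, and let $Z'$ be its image in $G_k/B_k$. The image of $\cW_k$ in $(G_k/B_k)\times T_k$ has dimension $d_k'+\dim T_k$. Let $c$ be the codimension of $Z_E'$ in it, and put $\nu=\dim Z_E-\dim Z_E'$. Proposition \ref{divisor} becomes
\begin{equation}\label{upper}
\nu+\sum_{i<k}(d_i-d_i')\ge s+c-1.
\end{equation}
The fibres of $Z_E\to Z_E'$ have dimension at least $\nu$, and they embed in fibres of $Z\to G_k/B_k$. So $\dim Z\ge\nu+\dim Z'$.

If $c=0$, then $Z'=X_k'$, and we apply (a) to $p'$. If $c\ge1$, we note that $E$ maps into $Z'$, so that $h_E(p_k)\ll h_{Z'}(p_k')+1$. Thus $p'$ is close to $Z'$, and we apply (b) to $p'$. In both cases
\[\dim Z'+\sum_{i<k}\dim X_i'\ge\rho'-c.\]
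Adding this to \eqref{upper} and using \eqref{fibres}, we obtain
\[\dim Z+\sum_{i<k}\dim X_i\ge s+\rho'-1\ge\rho-1.\qedhere\]
\end{proof}

\section{Proof of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $\gamma\in A^r$ be a tuple of elements of $\Gamma$ which span $\Gamma\otimes\QQ$. After multiplication by an integer, it generates a dense subgroup of an abelian subvariety $A'\subset A^r$. If $x\in\Gamma+H$, then $Nx-f(\gamma)\in H$ for some $N\ge1$ and some $f\in\Hom(A',A)$. So $(x,\gamma)$ lies in an algebraic subgroup of $A\times A'$ of the same codimension as $H$. We apply Theorem \ref{main} to $Z\times\{\gamma\}$, noting that $h_{Z\times\{\gamma\}}(x,\gamma)=h_Z(x)+O(1)$. A proper algebraic subgroup of $A\times A'$ cannot contain $A\times\{\gamma\}$. So it meets this set in finitely many translates of proper abelian subvarieties.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
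The point $(\phi y,y)$ lies on the graph of $\phi$, which has codimension $\dim A\ge\dim(Z\times V)+2$. For $y\in V$ we have $h_{Z\times V}(\phi y,y)=h_Z(\phi y)+O(1)$. Every proper algebraic subgroup lies in the kernel of a non-zero homomorphism, so Theorem \ref{main} gives the first statement. For the second, note that $n\alpha_j+\beta_j\neq0$ for large $n$, and that its kernel is then finite because $A$ is simple.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor3}]
We apply Corollary \ref{cor2} to $V$ and the origin of $B$. If $\phi$ is surjective and $\alpha_j\phi+\beta_j=0$, then $\beta_j\ne0$ and $\ker\phi\subset\ker\beta_j$. We exclude these $\phi$. For every other $\phi$, since $V$ is weak-transverse,
\begin{equation}\label{pointwise}
h_{\{0\}}(\phi y)\ll\epsilon\|\phi\|^2\hh(y)+C
\end{equation}
holds on a dense open subset $U$ of $V\setminus\ker\phi$. We take $U$ smooth. The implied constants here and below depend neither on $\phi$ nor on $\epsilon$.

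Fix a symmetric ample bundle $\mathcal M$ on $\mathcal B$, and sections $s_i$ which generate its product with the ideal of the zero section. Let $\ell_1,\dots,\ell_d,\ell_0$ be pull-backs under $\phi$ of combinations $\sum\zeta_is_i$. We take the coefficients to be roots of unity of rapidly increasing prime orders. They are then as general as we wish, in characteristic $0$ and in the finitely many residue characteristics of the points $\xi$. Adjoining them is unramified at these points, so it multiplies the sum to be bounded by the degree of the extension.

We may thus assume three things. First, $\ell_1,\dots,\ell_d$ cut out a reduced finite set $\Sigma\subset U$ on $V\setminus\ker\phi$. Second, they form a system of parameters of the special fibre at each $\xi$. Then every component of their zero locus through $\xi$ is the closure of a point of $\Sigma$. Third, $\ell_0$ generates the ideal of $\ker\phi$ on each branch of such a component at $\xi$. The multiplicity $e_\xi$ is at most that of $(\ell_0,\dots,\ell_d)$. So the associativity formula for multiplicities gives
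\[\frac1{[K:\QQ]}\sum_\xi e_\xi\log\#k(\xi)\le\sum_{y\in\Sigma}\big(h_{\{0\}}(\phi y)+O(1)\big).\]

The $\ell_i$ are small sections of the nef bundle $\ov N$ obtained from $\phi^*\ov{\mathcal M}$ by a fixed rescaling of the canonical metric. We cut $V$ by them successively, discarding the components which lie in $\ker\phi$. This gives
\[\#\Sigma\le N^d\cdot V\ll\|\phi\|^{2d},\qquad\sum_{y\in\Sigma}\hh(y)\le\ov M_A\cdot\ov N^d\cdot V\ll\|\phi\|^{2d}.\]
By \eqref{pointwise}, the sum over $\xi$ is $O\big(\epsilon\|\phi\|^{2d+2}+(C+1)\|\phi\|^{2d}\big)$. As $\epsilon$ is arbitrary, the corollary follows.
\end{proof}

\end{document}
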